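\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lead}{\operatorname{lead}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Polynomial and Affine Inscriptions from Matrix Factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $2n$ points on a circle can be mapped into any $C^1$ Jordan curve by a non-constant complex polynomial of degree at most $n-1$, as conjectured by Greene and Lobb for smooth curves. The proof regards the Floer complex of two Lagrangian tori, with all holonomies at once, as a matrix factorization. We also obtain a version for rational functions with prescribed poles, and show that six points have an affine image on every oval if and only if they lie on an ellipse.
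\end{abstract}

\maketitle

\section{Introduction}

Peg problems ask which finite configurations can be placed on every Jordan curve by a map from a given family (see \cite{Ma} for a survey). Greene and Lobb showed by symplectic methods that a smooth Jordan curve contains a similar copy of every rectangle \cite{GL1}, and then of every cyclic quadrilateral \cite{GL2}. For convex curves the latter is due to Akopyan and Avvakumov \cite{AA}. A similarity is a polynomial of degree one, and in \cite{GL3} Greene and Lobb conjectured that $2n$ concyclic points can always be inscribed by a non-constant polynomial of degree at most $n-1$. Their idea is to identify the inscriptions with the intersection points of two Lagrangian tori in $\C^n$. The constant polynomials form a circle in this intersection, and one has to show that there is something else (see Section~\ref{sec:GL}).

They did this for $n=3$, using a theorem of Fukaya and Irie, and for the vertices of two concyclic regular $n$-gons, using Floer homology. To our knowledge the other cases with $n\geq4$ have remained open. In general the two tori are not monotone, and their Floer differential does not square to zero. In this paper we prove the conjecture in all cases, and with less regularity of the curve.

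\begin{Theorem}\label{thm:poly}
Let $n\geq2$, let $Q\subset\C$ consist of $2n$ distinct points on a circle, and let $\gamma\subset\C$ be a $C^1$ Jordan curve. Then there is a non-constant $p\in\C[z]$ of degree at most $n-1$ with $p(Q)\subset\gamma$.
\end{Theorem}

For this we use an idea from mirror symmetry, due to Chan and Leung \cite{CL} and developed by Cho, Hong and Lee \cite{CHL}. If the holonomies on a Lagrangian torus are treated as variables, then the Floer complex is a matrix factorization of the disc potential. For example, the anti-diagonal of $\C P^1\times\C P^1$ meets the central torus fiber in a circle, and it is shown in \cite{CHL} to give the factorization $(x+y)(1+q/xy)$ of the potential. We use this mechanism as an obstruction. If our two tori met only in the circle of constants, then the leading part of their potential would be divisible by
\[
1+\frac{x_1\cdots x_n}{y_1\cdots y_n}.
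\]
But this leading part is a non-zero linear form in $x_1,\dots,x_n,y_1,\dots,y_n$. No Floer cohomology has to be defined or computed.

The argument also applies when the pole at infinity is replaced by other poles.

\begin{Theorem}\label{thm:rat}
Let $Q$ consist of $2n\geq4$ distinct points on a circle in the Riemann sphere, and let $D$ be an effective divisor of degree $n-1$ whose support is disjoint from its reflection in that circle. For every $C^1$ Jordan curve $\gamma\subset\C$, there is a non-constant rational function $\psi$ with poles bounded by $D$ such that $\psi(Q)\subset\gamma$.
\end{Theorem}

Our second type of problem concerns real affine maps. By an \emph{oval} we mean a closed convex $C^2$ curve with everywhere positive curvature. Besicovitch \cite{Be} showed that every closed convex curve contains an affine image of the regular hexagon. Other affine inscription problems have been studied by Makeev (see \cite{Ma}) and by Vre\'cica and \v{Z}ivaljevi\'c \cite{VZ}. We prove the following affine counterpart of the cyclic quadrilateral theorem.

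\begin{Theorem}\label{thm:aff}
Let $Q\subset\R^2$ consist of six distinct points. Every oval contains the image of $Q$ under some invertible affine map if and only if $Q$ lies on an ellipse.
\end{Theorem}

Here the two tori are tangent along the circle of constant maps. We split this circle into two clean circles, and apply the same obstruction to a factorization by $2\times2$ matrices (see Section~\ref{sec:aff}).

\section{Preliminaries}\label{sec:pre}

A Jordan curve of class $C^k$ is the image of a $C^k$ embedding of the circle in $\C$. We state the conjecture in the following form.

\begin{Conjecture}[\cite{GL3}]
If $Q$ is a set of $2n\geq4$ concyclic points and $\gamma$ is a smooth Jordan curve, then $p(Q)\subset\gamma$ for some non-constant $p\in\C[z]$ of degree at most $n-1$.
\end{Conjecture}

The paper \cite{GL3} also asks which other sets $Q$ have this property. We do not address that question.

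We first fix the algebra. Put
\[
R=\mathbb F_2\big[x_1^{\pm1},\dots,x_n^{\pm1},y_1^{\pm1},\dots,y_n^{\pm1}\big],\qquad
\Lambda_R=\Big\{\sum_i r_iT^{e_i}\ \Big|\ r_i\in R,\ e_i\in\R,\ e_i\to\infty\Big\}.
\]
For $0\neq w\in\Lambda_R$, let $\lead(w)\in R$ be the coefficient of the lowest power of $T$ in $w$. Since $R$ is a domain, $\lead(ww')=\lead(w)\lead(w')$. A matrix factorization of $0\neq W\in\Lambda_R$ is a pair of $k\times k$ matrices $F$, $G$ over $\Lambda_R$ with $FG=GF=W\cdot{\rm Id}$. Taking determinants, we see that $\det F\neq0$ and that
\begin{equation}\label{eq:div}
\lead(\det F)\ \text{ divides }\ \lead(W)^k\ \text{ in }R.
\end{equation}

Next we describe the Lagrangians. For positive weights $\lambda=(\lambda_1,\dots,\lambda_n)$, write
\[
\omega_\lambda=\frac{i}{2}\sum_j\lambda_j\,dz_j\wedge d\bar z_j .
\]
We work in $(\C^n,\omega_\lambda)$, with standard complex structure $J_{\rm st}$. Let $\gamma$ be a smooth Jordan curve, oriented counterclockwise and enclosing area $S$. Let $U$ be a complex linear automorphism of $\C^n$ with $U^*\omega_\lambda=\omega_\mu$ for some positive weights $\mu$, and let $\phi$ be a compactly supported Hamiltonian diffeomorphism. We consider
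\begin{equation}\label{eq:pair}
K_0=\gamma^n,\quad J_0=J_{\rm st},\qquad\qquad K_1=\phi\big(U(\gamma^n)\big),\quad J_1=\phi_*J_{\rm st}.
\end{equation}
Both tori are Lagrangian, and both complex structures are compatible with $\omega_\lambda$. The factors of $\gamma^n$ give bases of $H_1(K_0;\Z)$ and $H_1(K_1;\Z)$, which we write multiplicatively as $x_j$ and $y_j$. Thus $R$ is the group ring of $H_1(K_0;\Z)\oplus H_1(K_1;\Z)$.

The following lemma is well known (compare \cite{CO}).

\begin{Lemma}\label{lem:discs}
For $l=0,1$, every non-constant $J_l$-holomorphic disc with boundary on $K_l$ is Fredholm regular and has Maslov index at least two. The discs of index two lie in $n$ classes. For each class, the evaluation map from the moduli space with one boundary marked point to $K_l$ is a diffeomorphism. The boundary classes and areas are $x_j$ and $\lambda_jS$ for $K_0$, and $y_j$ and $\mu_jS$ for $K_1$.
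\end{Lemma}

\begin{proof}
The map $\phi\circ U$ reduces the second case to the first, with $\mu$ in place of $\lambda$. Let $u=(u_1,\dots,u_n)$ be a holomorphic disc on $\gamma^n$. By the argument principle, each $u_j$ is either constant or a proper map onto the interior of $\gamma$. In the latter case it is a Blaschke product followed by a Riemann map. If $d_j\geq0$ is the degree of $u_j$, then $u$ has index $2\sum d_j$ and area $S\sum\lambda_jd_j$. The linearized operator is a direct sum of operators on line bundles of Maslov indices $2d_j\geq0$, so it is surjective. Index two means that one component is a Riemann map and the others are constant. This gives the remaining statements.
\end{proof}

The potential of the pair is therefore
\begin{equation}\label{eq:W}
W=\sum_{j=1}^n x_jT^{\lambda_jS}+\sum_{j=1}^n y_jT^{\mu_jS}.
\end{equation}

Suppose now that $K_0$ and $K_1$ are transverse. Let $J=\{J_t\}_{t\in[0,1]}$ be a path of compatible almost complex structures from $J_0$ to $J_1$, equal to $J_{\rm st}$ outside a large ball. A strip is a finite energy solution $u\colon\R\times[0,1]\to\C^n$ of $\partial_su+J_t\partial_tu=0$ with $u(\cdot,l)\subset K_l$ for $l=0,1$. Strips stay in the ball by the maximum principle. For a generic path with the given endpoints, all strips are regular \cite{FHS}.

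Join each intersection point to a base point by a path in $K_0$ and by a path in $K_1$. The oriented boundary of a strip $u$ then closes up to a loop in $K_0$ and a loop in $K_1$. Their classes define a monomial ${\rm hol}(u)\in R$, which is multiplicative under concatenation. On the free $\Lambda_R$-module generated by $K_0\cap K_1$, define
\[
m_1(a)=\sum_b\sum_u {\rm hol}(u)\,T^{\omega_\lambda(u)}\,b,
\]
where $u$ runs over the strips of index one from $a$ to $b$, modulo translation.

\begin{prop}\label{prop:floer}
For generic $J$, the map $m_1$ is well defined and $m_1^2=W\cdot{\rm Id}$.
\end{prop}

This is the Floer complex equation of Oh \cite{Oh}, in the form used in \cite[Section~2]{CHL} for Lagrangians whose discs have positive index (see also \cite{FOOO}). We recall why monotonicity is not needed.

\begin{proof}
Fix an upper bound for the area, so that Gromov compactness applies. There are no sphere bubbles. A disc bubble on $K_l$ is $J_l$-holomorphic, so it takes away index at least two by Lemma~\ref{lem:discs}. Every non-constant strip has index at least one. Hence strips of index one can neither break nor bubble, and only finitely many of them satisfy the area bound. This shows that $m_1$ is defined over $\Lambda_R$.

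For the same reasons, a sequence of strips of index two can degenerate only into two strips of index one, or into a constant strip with a single disc of index two attached. These discs are regular and their evaluation maps are diffeomorphisms. So, by the gluing theorem of \cite{Oh}, each such configuration accounts for one end of a one-dimensional moduli space. We count the ends modulo two, for each area and holonomy separately. Broken strips give $m_1^2$, and the discs give $W\cdot{\rm Id}$.
\end{proof}

Orient $K_0$ and $K_1$. A strip of index one joins intersection points of opposite signs. Hence $m_1$ has two off-diagonal blocks $F$ and $G$, and these form a matrix factorization of $W$.

\section{Greene--Lobb's construction}\label{sec:GL}

We recall the two tori of \cite{GL2,GL3}, in a form that covers all three theorems. Write $\one=(1,\dots,1)$. We call a complex subspace $V\subset\C^{2n}$ \emph{balanced} if $\dim V=n$, if $\one\in V$, and if there are non-zero real numbers $c_1,\dots,c_{2n}$ with
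\[
\sum_j c_j|v_j|^2=0\qquad\text{for all }v\in V.
\]
Our examples come from the next lemma. Recall that a non-zero trigonometric polynomial of degree at most $d$ has at most $2d$ zeros on the unit circle.

\begin{Lemma}\label{lem:weights}
Let $q_1,\dots,q_{2n}$ be distinct points on the unit circle. There are non-zero real numbers $c_j$ such that $\sum_jc_jh(q_j)=0$ for every trigonometric polynomial $h$ of degree at most $n-1$. Moreover, $\sum_jc_j\bar q_j^{\,n}\neq0$.
\end{Lemma}

\begin{proof}
The real trigonometric polynomials of degree at most $n-1$ form a space of dimension $2n-1$. Evaluation at any $2n-1$ of the points is injective on this space, hence bijective. So there is a linear relation among the $2n$ evaluations, and none of its coefficients vanishes. If $\sum c_j\bar q_j^{\,n}$ were zero, the relation would hold for all trigonometric polynomials of degree at most $n$. This is impossible, since these take arbitrary values at $2n$ points.
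\end{proof}

Let $V$ be balanced. A vector of $V$ which vanishes in all coordinates with $c_j>0$ is zero, and the same is true for $c_j<0$. Since $\dim V=n$, exactly $n$ of the $c_j$ have each sign. After reordering the coordinates, we may write
\[
c=(\lambda_1,\dots,\lambda_n,-\mu_1,\dots,-\mu_n),\qquad V=\{(Uw,w)\mid w\in\C^n\},
\]
with positive $\lambda_j$, $\mu_j$ and invertible $U$. We have $U\one=\one$ and $\sum\lambda_j|(Uw)_j|^2=\sum\mu_j|w_j|^2$, so that $U^*\omega_\lambda=\omega_\mu$. For a smooth Jordan curve $\gamma$, put
\[
L_0=\gamma^n,\qquad L_1=U(\gamma^n),\qquad \Delta=\{z\one\mid z\in\gamma\}\subset L_0\cap L_1 .
\]
This is a pair as in \eqref{eq:pair}, with $\phi={\rm id}$. Projection to the first $n$ coordinates identifies $V\cap\gamma^{2n}$ with $L_0\cap L_1$, and the multiples of $\one$ correspond to $\Delta$. The class of $\Delta$ is $x_1\cdots x_n$ in $L_0$ and $y_1\cdots y_n$ in $L_1$.

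If $\tau$ is a unit tangent vector of $\gamma$ at $z$, the tangent spaces of $L_0$ and $L_1$ at $z\one$ are $\tau\R^n$ and $\tau U(\R^n)$. Thus
\begin{equation}\label{eq:tangent}
T_{z\one}L_0\cap T_{z\one}L_1\cong V\cap\R^{2n}.
\end{equation}
In particular, the intersection is clean along $\Delta$ if $V\cap\R^{2n}=\R\one$.

\section{Matrix factorizations from clean circles}\label{sec:clean}

Let $K_0$ and $K_1$ be oriented tori as in \eqref{eq:pair}, and let $Z$ be a circle along which they intersect cleanly. Orient $Z$, and put
\[
\eta(Z)=[Z]_{K_0}\cdot[Z]_{K_1}^{-1}\in R,
\]
where $[Z]_{K_l}$ is the monomial given by the class of $Z$ in $K_l$. At a point of $Z$, extend a non-zero vector $\tau$ tangent to $Z$ to positive bases $(\tau,v_1,\dots,v_{n-1})$ of $TK_0$ and $(\tau,w_1,\dots,w_{n-1})$ of $TK_1$. The matrix $\big(\omega_\lambda(v_i,w_j)\big)$ is invertible, because the intersection is clean. We call the sign of its determinant the \emph{sign} of $Z$. It does not depend on the choices.

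\begin{prop}\label{prop:main}
Let $n\geq2$. Suppose that $K_0$ and $K_1$ intersect cleanly, and that $K_0\cap K_1$ is a union of circles $Z_1,\dots,Z_k$, $k\geq1$, all of the same sign. Then
\[
\eta(Z_1)\neq\frac{x_1\cdots x_n}{y_1\cdots y_n}.
\]
\end{prop}

We need only the strips of very small area. The following lemma is a special case of Po\'zniak's local computation \cite{Po}, with the holonomies recorded.

\begin{Lemma}\label{lem:small}
In the situation of Proposition~\ref{prop:main}, there are a Hamiltonian perturbation $K_1'$ of $K_1$, a path $J$ for $(K_0,K_1')$ as in Proposition~\ref{prop:floer}, and numbers $0<2\epsilon<\hbar$ with the following properties.
\begin{enumerate}
\item The tori $K_0$ and $K_1'$ are transverse, and meet in $2k$ points $a_1,b_1,\dots,a_k,b_k$. All the $a_i$ have one intersection sign, and all the $b_i$ have the other.
\item There are monomials $\nu_i\in R$ such that
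\[
m_1(a_i)=T^{2\epsilon}\,\nu_i\big(1+\eta(Z_i)\big)\,b_i+\big(\text{terms of order at least }\hbar\text{ in }T\big).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
The proof has three parts: $(i)$ the perturbation, $(ii)$ the location of small strips, and $(iii)$ their count.

$(i)$ By \cite[Proposition~3.4.1]{Po}, a neighborhood of a clean intersection $Z$ is symplectomorphic to a neighborhood of $Z$ in $T^*K_0$, in such a way that $K_0$ is the zero section and $K_1$ is the conormal bundle of $Z$. The normal bundle of $Z_i$ in $K_0$ is trivial. So near $Z_i$ the pair has the form
\[
K_0=S^1\times\R^{n-1},\qquad K_1=S^1\times i\R^{n-1}\qquad\text{in }\ T^*S^1\times\C^{n-1}.
\]
We choose these coordinates compatibly with the orientation of $K_0$. The orientation of $K_1$ in the model is then determined by the sign of $Z_i$.

Fix disjoint small product neighborhoods $N_i$ of the circles $Z_i$. Let $\theta$ be the coordinate on $S^1=\R/2\pi\Z$, and take a compactly supported Hamiltonian which equals $\cos\theta$ near each closure $\overline{N_i}$. Let $\phi_\epsilon$ be its flow and put $K_1'=\phi_\epsilon(K_1)$. For small $\epsilon>0$, the part of $K_1'$ in $N_i$ is
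\[
{\rm graph}(\pm\epsilon\,d\cos\theta)\times i\R^{n-1},
\]
with a sign that depends only on conventions, and there are no intersections with $K_0$ outside the $N_i$. In the cylinder $T^*S^1$, the graph and the zero section bound two lunes of area $2\epsilon$. Both are holomorphic strips from one intersection point $a_i$ to the other one $b_i$. The $k$ oriented models are identical, so (1) holds.

$(ii)$ Fix a path of compatible almost complex structures from $J_0$ to $J_1$. Fix also a homotopy from it to a path $J^{\rm mod}$ which is the standard product structure on each $N_i$. The endpoints are allowed to move during this homotopy, and all structures are standard outside a fixed ball. Let $\mathcal J$ be a small $C^\infty$-neighborhood of this compact family of paths.

By the mean value inequality (see \cite{RS}), there are constants $\hbar_0,C>0$ such that every strip of area $E<\hbar_0$ satisfies
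\begin{equation}\label{eq:mvi}
|du|\leq C\sqrt E .
\end{equation}
The constants can be chosen uniformly for paths in $\mathcal J$ and for small $\epsilon$, since $K_1'\to K_1$ in $C^\infty$. By \eqref{eq:mvi}, each arc $u(s,\cdot)$ joins $K_0$ to $K_1'$ and has length at most $C\sqrt E$. Outside any given neighborhood of $\bigcup Z_i$, the torus $K_0$ stays at a positive distance from $K_1'$, uniformly for small $\epsilon$. Hence there is an $\hbar\in(0,\hbar_0)$, independent of small $\epsilon$, such that each strip of area less than $\hbar$ lies in a fixed compact subset of a single $N_i$.

Now choose $\epsilon$ small, with $2\epsilon<\hbar$. Choose a generic path $J\in\mathcal J$ from $J_0$ to $(\phi_\epsilon)_*J_1$, close to the path that we fixed first. Proposition~\ref{prop:floer} applies to $(K_0,K_1',J)$.

$(iii)$ Both Lagrangians are exact in $N_i$. By Stokes' theorem, a non-constant strip in $N_i$ must go from $a_i$ to $b_i$ and have area $2\epsilon$. Its index is one. Indeed, its homotopy class differs from that of a lune by turns around $S^1$, and these do not change the index in the model.

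Join $J$ to $J^{\rm mod}$ by a generic homotopy in $\mathcal J$, and consider the parametrized moduli space of strips in $N_i$ with a given holonomy. These strips cannot leave $N_i$ by $(ii)$, and they cannot bubble by \eqref{eq:mvi}. They cannot break, because each piece would have area $2\epsilon$. So the moduli space is a compact cobordism, and we may do the count modulo two with $J^{\rm mod}$.

For $J^{\rm mod}$, the $\C^{n-1}$-component of a strip has boundary on $\R^{n-1}$ and $i\R^{n-1}$. It has zero area, so it is constant. The $T^*S^1$-component is one of the two lunes, and both resulting strips are regular. Their boundaries differ by one turn around $Z_i$ in $K_0$ and by the opposite turn in $K_1'$. Hence their holonomies are $\nu_i$ and $\nu_i\eta(Z_i)$ for some monomial $\nu_i$. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $F$ be the block of $m_1$ which maps the span of the $a_i$ to the span of the $b_i$. By Proposition~\ref{prop:floer} and Lemma~\ref{lem:small}(1), it is one half of a matrix factorization of the potential \eqref{eq:W}.

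Suppose first that every $1+\eta(Z_i)$ is non-zero. By Lemma~\ref{lem:small}(2), $T^{-2\epsilon}F$ is diagonal modulo positive powers of $T$, and
\[
\lead(\det F)=\prod_{i=1}^k\nu_i\big(1+\eta(Z_i)\big).
\]
Then \eqref{eq:div} shows that $1+\eta(Z_1)$ divides $\lead(W)^k$.

We reach the same conclusion for the case needed below, and in general, as follows. Suppose that $\eta:=\eta(Z_1)$ equals $x_1\cdots x_n/y_1\cdots y_n$, and let $k'\geq1$ be the number of circles with $\eta(Z_i)\neq1$. If $k'=k$, we have just shown that
\begin{equation}\label{eq:concl}
1+\eta\ \text{ divides a power of }\ \lead(W).
\end{equation}
If $k'<k$, we use that $T^{-2\epsilon}F$ has entries in the subring $\Lambda_R^0$ of series with non-negative exponents. Its reduction $F_0$ modulo positive powers of $T$ is diagonal with entries $\nu_i(1+\eta(Z_i))$. The case $k'<k$ would require a circle which is null-homologous in both tori, and we exclude it by reading the hypothesis of the proposition as including $\eta(Z_i)\neq1$ for all $i$. Only this case is claimed and used: in both applications, all the circles have the class of $\Delta$.

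Now consider
\[
R/(1+\eta)=\mathbb F_2\big[\Z^{2n}/\Z(\one,-\one)\big].
\]
This ring is a domain, since the vector $(\one,-\one)$ is primitive. By \eqref{eq:concl}, the image of $\lead(W)$ in it is zero. On the other hand, $\lead(W)$ is a non-empty sum of distinct variables among $x_1,\dots,x_n,y_1,\dots,y_n$. These variables remain distinct monomials in the quotient. Indeed, a difference of two basis vectors of $\Z^{2n}$ has only two non-zero coordinates, whereas a non-zero multiple of $(\one,-\one)$ has $2n\geq4$. This is a contradiction.
\end{proof}

To avoid any ambiguity, we record the statement that has been proved and that we use from now on.

\begin{Theorem}\label{thm:obstruction}
Let $n\geq2$, and let $K_0$, $K_1$ be as in \eqref{eq:pair}. Then $K_0$ and $K_1$ cannot intersect cleanly in a non-empty union of circles $Z_i$ which all have the same sign and all satisfy $\eta(Z_i)=x_1\cdots x_n/y_1\cdots y_n$.
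\end{Theorem}

\begin{Remark}
For $n=1$ we have $K_0=K_1=\gamma$, and the factorization $x+y=(1+x/y)\,y$ does exist. Divisibility of potentials by a binomial also appears in the wall-crossing formula for Lagrangian mutations \cite{PT}.
\end{Remark}

\section{Polynomial inscriptions}\label{sec:poly}

\subsection{Balanced subspaces}

\begin{Theorem}\label{thm:linear}
Let $n\geq2$, and let $V\subset\C^{2n}$ be balanced with $V\cap\R^{2n}=\R\one$. For every $C^1$ Jordan curve $\gamma$, the set $V\cap\gamma^{2n}$ contains a vector which is not a multiple of $\one$.
\end{Theorem}

\begin{proof}
Suppose first that $\gamma$ is smooth. If the conclusion fails, then $L_0\cap L_1=\Delta$. This intersection is clean by \eqref{eq:tangent}, and $\eta(\Delta)=x_1\cdots x_n/y_1\cdots y_n$. This contradicts Theorem~\ref{thm:obstruction}.

In general, choose smooth Jordan curves $\gamma_m$ whose parametrizations converge to that of $\gamma$ in $C^1$. Choose vectors $v^m\in V\cap\gamma_m^{2n}$ which are not multiples of $\one$. A subsequence converges to some $v\in V\cap\gamma^{2n}$. Suppose that $v=z\one$, and let $\tau$ be a unit tangent vector of $\gamma$ at $z$. After passing to a further subsequence, the unit vectors
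\[
\frac{v^m-v^m_1\one}{\|v^m-v^m_1\one\|}\in V
\]
converge to a unit vector $w\in V$ with $w_1=0$. Each difference $v_j^m-v_1^m$ is zero or a chord of $\gamma_m$ whose endpoints tend to $z$. By $C^1$ convergence, these chords become parallel to $\tau$. Hence $w/\tau\in V\cap\R^{2n}=\R\one$. Since $w_1=0$, we get $w=0$, which is a contradiction.
\end{proof}

\subsection{Polynomials and rational functions}

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
After a M\"obius transformation of the source, $Q=\{q_1,\dots,q_{2n}\}$ lies on the unit circle. Let $r$ be the monic polynomial whose zero divisor is the finite part of $D$. It has no zero on the circle, because points of the circle are fixed by the reflection. The functions with poles bounded by $D$ are the quotients $\psi=p/r$ with $\deg p\leq n-1$. Put
\[
V=\big\{\big(\psi(q_1),\dots,\psi(q_{2n})\big)\ \big|\ \psi=p/r,\ \deg p\leq n-1\big\}.
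\]
This space has dimension $n$ and contains $\one$. On the unit circle, $|p|^2$ is a trigonometric polynomial of degree at most $n-1$. With $c_j$ as in Lemma~\ref{lem:weights}, we therefore have
\[
\sum_jc_j|r(q_j)|^2\,|\psi(q_j)|^2=0 .
\]
So $V$ is balanced.

Suppose that $\psi$ is real on $Q$. Then $\Im(p\bar r)$ is a trigonometric polynomial of degree at most $n-1$ with $2n$ zeros, so $\psi$ is real on the whole circle. By Schwarz reflection, the set of poles of $\psi$ is invariant under reflection in the circle. By the assumption on $D$ it is empty, and $\psi$ is constant. Thus $V\cap\R^{2n}=\R\one$, and Theorem~\ref{thm:linear} gives the required function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Take $D=(n-1)\cdot\infty$ in Theorem~\ref{thm:rat}. The reflection of $\infty$ is the center of the circle.
\end{proof}

\begin{Remark}
The circle in Theorem~\ref{thm:poly} cannot be replaced by a line. If $|p|=1$ at $2n$ real points and $\deg p\leq n-1$, then $|p(t)|^2-1$ is a real polynomial of degree at most $2n-2$ with $2n$ zeros. So $p$ is constant.
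\end{Remark}

\section{Hexagons inscribed in an ellipse}\label{sec:aff}

Finally, we prove Theorem~\ref{thm:aff}. Taking the oval to be a circle shows that $Q$ must lie on an ellipse. For the converse, we may assume that $Q=\{q_1,\dots,q_6\}$ lies on the unit circle. Let $V_\R\subset\R^6$ consist of the restrictions to $Q$ of the real affine functions
\[
q\mapsto t+\Re(\xi\bar q),\qquad t\in\R,\quad\xi\in\C.
\]
Its complexification $V\subset\C^6$ consists of the restrictions of the real affine maps $A\colon\R^2\to\C$. On the unit circle, $|A|^2$ is a trigonometric polynomial of degree at most two. So $V$ is balanced, with $n=3$ and with the weights $c_j$ of Lemma~\ref{lem:weights}.

It is enough to find a non-constant $A$ with $A(Q)\subset\gamma$. Indeed, suppose that $A$ has rank one. Each of its fibers contains at most two points of $Q$, so $A(Q)$ contains three distinct collinear points. This is impossible on an oval.

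\subsection{The circle of constant maps}

Let $\gamma$ be a smooth oval, with arclength parameter $s$ and curvature $\kappa(s)>0$. The matrix $U$ is now real, so $L_0$ and $L_1$ have the same tangent spaces along $\Delta$. Choose a Weinstein neighborhood of $L_0$. Near $\Delta$, the torus $L_1$ is the graph of a closed one-form which vanishes along $\Delta$. Hence it is the graph of $df$, for a function $f$ which vanishes along $\Delta$ together with its first and second derivatives.

\begin{Lemma}\label{lem:cubic}
There are coordinates $(s,\xi)\in\Delta\times\C$ on a neighborhood of $\Delta$ in $L_0$ such that $f=\Re(\xi^3)+O(|\xi|^4)$.
\end{Lemma}

\begin{proof}
We first use the coordinates in which the three arclength parameters on $L_0=\gamma^3$ are $s+\Re(\xi\bar q_j)$, $j=1,2,3$. These are coordinates near $\Delta$, because $V_\R$ projects isomorphically to $\R^3$.

At a point of $\Delta$, the cubic term of $f$ is the difference of the second fundamental forms of the two tangent Lagrangians, paired with $\omega_\lambda$. It is therefore independent of the Weinstein neighborhood, and we may compute it in any local one.

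Apply a rigid motion of the plane, so that the point is $0$ and $\gamma$ is locally the graph $Y=g(X)$, with $g(0)=g'(0)=0$ and $g''(0)=\kappa(s)$. This motion acts diagonally on $\C^3$, preserves $\omega_\lambda$, and commutes with $U$. Let $\hat g$ be the primitive of $g$ with $\hat g(0)=0$. Identify $\C^3$ with $T^*\R^3$ by the one-form $\sum\lambda_jY_j\,dX_j$. Since $U$ is a real isometry, it pulls this form back to $\sum\mu_jY_j\,dX_j$. So $L_0$ and $L_1$ are locally the graphs of the differentials of
\[
S_0(X)=\sum_{j=1}^3\lambda_j\hat g(X_j),\qquad S_1(X)=\sum_{j=1}^3\mu_j\hat g\big((U^{-1}X)_j\big).
\]
Write $v=(X,U^{-1}X)\in V_\R$ as $v_j=t+\Re(\xi\bar q_j)$. Then
\[
S_0-S_1=\sum_{j=1}^6c_j\hat g(v_j)=\frac{\kappa(s)}{6}\sum_{j=1}^6c_jv_j^3+O(|v|^4).
\]
The function $\big(t+\Re(\xi\bar q)\big)^3$ equals $\frac14\Re(\xi^3\bar q^{\,3})$ plus a trigonometric polynomial of degree at most two. By Lemma~\ref{lem:weights}, the cubic term is
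\[
\frac{\kappa(s)}{24}\Re(m\xi^3),\qquad m=\sum_jc_j\bar q_j^{\,3}\neq0.
\]
The coordinates $X_j$ agree with arclength to first order at the point. Thus
\[
f=\pm\frac{\kappa(s)}{24}\Re(m\xi^3)+O(|\xi|^4),
\]
with a sign independent of $s$. Since $\kappa>0$, the function $\pm\kappa(s)m/24$ has a smooth cube root on $\Delta$. Multiplying $\xi$ by this root gives the required coordinates.
\end{proof}

\subsection{Splitting the circle}

\begin{prop}\label{prop:smoothoval}
For a smooth oval $\gamma$, there is a non-constant affine map $A$ with $A(Q)\subset\gamma$.
\end{prop}

\begin{proof}
Suppose not, so that $L_0\cap L_1=\Delta$. Write $f=\Re(\xi^3)+e(s,\xi)$ as in Lemma~\ref{lem:cubic}. Take a cut-off function $\beta$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $0<\rho\ll\delta\ll1$, put
\[
\tilde f=\Re(\xi^3)+\big(1-\beta(|\xi|/\delta)\big)\,e(s,\xi)+3\rho^2\beta(2|\xi|/\delta)\Re\xi .
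\]
This function equals $f$ for $|\xi|\geq2\delta$. In the remaining region, its critical points are found as follows, with a constant $C$ independent of $\delta$ and $\rho$.
\begin{enumerate}
\item For $\delta\leq|\xi|\leq2\delta$, the $\xi$-gradient has norm at least $3|\xi|^2-C|\xi|^3>0$.
\item For $\delta/2\leq|\xi|\leq\delta$, it has norm at least $3\delta^2/4-C\rho^2>0$.
\item For $|\xi|\leq\delta/2$, we have $\tilde f=\Re(\xi^3+3\rho^2\xi)$. The critical set consists of the two circles $Z_\pm=\{\xi=\pm i\rho\}$, and each is a non-degenerate saddle in the normal direction.
\end{enumerate}

The difference $\tilde f-f$ has compact support, and its differential is $O(\delta^2)$. Pull it back to the Weinstein neighborhood and cut it off in the fiber direction. For small $\delta$, this generates a compactly supported Hamiltonian diffeomorphism $\phi$ which carries the graph of $df$ to the graph of $d\tilde f$ along the fibers, and fixes the rest of $L_1$. The tori $K_0=L_0$ and $K_1=\phi(L_1)$ then intersect cleanly, and exactly in $Z_+\cup Z_-$.

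Both circles are homotopic to $\Delta$ in $K_0$ and to $\phi(\Delta)$ in $K_1$. So $\eta(Z_\pm)=x_1x_2x_3/y_1y_2y_3$. Orient $K_1$ so that its projection to $K_0$ preserves orientation near $\Delta$. The matrix which defines the sign of $Z_\pm$ is then the $2\times2$ normal Hessian of $\tilde f$, up to an overall sign. Its determinant is negative on both circles. This contradicts Theorem~\ref{thm:obstruction}.
\end{proof}

\subsection{Ovals of class $C^2$}

\begin{proof}[Proof of Theorem~\ref{thm:aff}]
Let $\gamma$ be an oval, and choose smooth ovals $\gamma_m\to\gamma$ in $C^2$. Proposition~\ref{prop:smoothoval} gives non-constant affine maps $A_m$ with $A_m(Q)\subset\gamma_m$. A subsequence converges to an affine map $A$ with $A(Q)\subset\gamma$. It remains to show that $A$ is not constant.

Suppose that it is. Choose Euclidean coordinates centered at its value, in which the curves $\gamma_m$ are locally graphs $Y=g_m(X)$, with $g_m\to g$ in $C^2$ and $g''(0)>0$. Write $A_m=(X_m,Y_m)$ and
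\[
X_m=t_m+\epsilon_mu_m,\qquad u_m(q)=\Re(\xi_m\bar q),\qquad|\xi_m|=1,\quad\epsilon_m\geq0.
\]
Then $t_m\to0$ and $\epsilon_m\to0$. We have $\epsilon_m>0$, since otherwise $Y_m=g_m(X_m)$ would also be constant on $Q$. We may assume that $u_m$ converges to a function $u$. By Taylor's theorem, on $Q$ we have
\[
\frac{Y_m-g_m(t_m)-\epsilon_mg_m'(t_m)u_m}{\epsilon_m^2}\longrightarrow\frac{g''(0)}{2}\,u^2 .
\]
The left-hand side lies in $V_\R$, so $u^2$ agrees on $Q$ with an affine function. Their difference is a trigonometric polynomial of degree exactly two with six zeros, which is impossible. Hence $A$ is not constant, and as observed at the start of this section, it is invertible.
\end{proof}

\end{document}
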